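\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[First moments for $\GL_{2n}\times\GL_n$]{The first moment of Rankin--Selberg $L$-functions on $\GL_{2n}\times\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and let $\Pi$ be any cuspidal representation of $\PGL_{2n}$ over $\Q$. We average $L(1/2,\Pi\times\pi)$, divided by a square root of its root number at $N$, over cusp forms $\pi$ on $\GL_n$ of level $N$. We express this moment through a torus period of one fixed automorphic function on $\GL_2$. In every rank, this gives an asymptotic formula with a power saving at prime level, square root cancellation in mean square over the nebentypus, and a quantitative non-vanishing theorem.
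\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most strong estimates for Rankin--Selberg $L$-functions come from first moments
\begin{equation}\label{general}
\sum_{\pi\in\mathcal F}L(1/2,\Pi\times\pi),
\end{equation}
where $\Pi$ is a given automorphic representation and $\mathcal F$ is a family on $\GL_n$. The difficulty grows with the degree of $\Pi$.

Take first $n=2$. For $\Pi$ of degree $2$, Holowinsky and Templier \cite{HT} and Hu \cite{Hu} bounded \eqref{general} well enough to reach the Weyl exponent in hybrid ranges, assuming that the terms are nonnegative. Peng \cite{Peng} did the same with joint ramification, using small families on which the root number is constant. Unconditional Weyl bounds come from moments in which $\Pi$ has degree $4$; see \cite{BJN,Wang,Yang}. In the level aspect, degree $4$ is understood when $\Pi$ is assembled from smaller groups: isobaric of type $2+2$ \cite{KMV,AK} or $3+1$ \cite{BK}, or a tensor product \cite{Zac}. For a general cusp form on $\GL_4$, the trace formula and Voronoi summation return a sum as long as the original one. Blomer, Li and Miller \cite{BLM} turned this deadlock into a reciprocity law and a non-vanishing theorem, but it gives no asymptotic formula.

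For general $n$ the corresponding degree is $2n$. It is the degree of the second moment on $\GL_n\times\GL_n$, which Jana \cite{Jana} evaluated in the archimedean aspect. Reciprocity for the type $(n+1)+(n-1)$ is due to Jana and Nunes \cite{JN}. Both arguments use the factorization of the $L$-function.

Here we treat every cuspidal $\Pi$ on $\PGL_{2n}$, for every $n\ge2$. Fix a finite set of places $S$ which contains $\infty$, a prime $p$ and the primes at which $\Pi$ ramifies. Fix a test function $f$ on $\GL_n(\Q_S)$ which is cuspidal at $p$. Let $\mathcal F(N,\chi)$ be the set of unitary cuspidal representations of $\GL_n$ with central character $\chi$ whose conductor outside $S$ is $N$. Put
\begin{equation}\label{moment}
\mathcal M(N,\chi)=\sum_{\pi\in\mathcal F(N,\chi)}\omega_f(\pi)\,\varepsilon_N(\pi)^{n}\,L^S(1/2,\Pi\times\pi),
\end{equation}
where $\varepsilon_N(\pi)=\prod_{q\mid N}\epsilon(1/2,\tilde\pi_q,\psi_q)$ and $\omega_f(\pi)$ is the harmonic weight of the Kuznetsov formula (Definition \ref{weight}). For trivial $\chi$, the root number of $\Pi\times\pi$ at $N$ is $\varepsilon_N(\pi)^{-2n}$, so the terms are normalized like Hardy's function. If in addition $n=2$, then $\varepsilon_N(\pi)^2=1$ and \eqref{moment} is the ordinary first moment. The family has size about $N^{n-1}$, and $\Pi$ and $\pi$ may both ramify at $p$.

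\begin{theorem}\label{Thm1}
For primes $N\notin S$ we have
\[
\mathcal M(N,1)=N^{n/2}(A\log N+B)+O_{\Pi,f}\big(N^{\frac{n-1}2+\theta}+N^{n\vartheta}\big),
\]
where $A$ and $B$ depend only on $\Pi$ and $f$. Here $\theta=7/64$, and $\vartheta$ is any exponent towards the Ramanujan conjecture for $\Pi$. One may always take $\vartheta=\frac12-\frac1{4n^2+1}$, so the error saves a power of $N$.

More generally, there are meromorphic functions $D,D^*$ on $\operatorname{Re}w>\theta-1/2$ such that, for fixed real $\tau\ne0$,
\begin{multline}\label{tau}
\mathcal M(N,|\cdot|^{i\tau})=N^{n/2}\big(N^{i\tau}D(i\tau)+N^{-i\tau}D^*(-i\tau)\big)\\
+O_{\Pi,f,\tau}\big(N^{\frac{n-1}2+\theta}+N^{n\vartheta}\big).
\end{multline}
For suitable $f$ the function $D$ is not identically zero.
\end{theorem}

\begin{remark}
For tempered $\Pi$ the error is the square root of the size of the family, up to $N^\theta$. For $n\ge3$ the theorem shows more cancellation than the Lindel\"of hypothesis gives term by term, namely $N^{n-1+\epsilon}$. The constant $A$ is a period of a vector in $\Pi$: the Shalika period if $n=2$, and the Ginzburg--Rallis period \cite{GR} if $n=3$.
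\end{remark}

Behind this lies a reciprocity law whose dual side is on $\GL_2$, whatever $n$ is. It is cleanest for primitive nebentypus, and it holds at every level, prime powers included. Write $\ba(z)=\mat z001$ and $\bn(t)=\mat1t01$. Let $t_N$ be the adele equal to $1/N$ at the primes dividing $N$ and to $0$ elsewhere.

\begin{theorem}\label{Thm2}
There is a smooth, rapidly decreasing function $F$ on the quotient $\PGL_2(\Q)\backslash\PGL_2(\A)$, spherical outside $S$ and depending only on $\Pi$ and $f$, with the following property. For all $N$ coprime to $S$ and all unitary Hecke characters $\chi$ of conductor $N$,
\[
\mathcal M(N,\chi)=N^{n/2}\prod_{q\mid N}\frac{1-q^{-n}}{\chi_q(N)}\int_{\Q^\times\backslash\A^\times}F(\ba(z)\bn(t_N))\chi(z)\,d^\times z .
\]
\end{theorem}

By Hecke's theory, the component of $F$ in a cuspidal representation $u$ of $\PGL_2$ contributes a multiple of $L(1/2,u\otimes\chi)$ to the right side.

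\begin{theorem}\label{Thm3}
Let $\chi$ run over the primitive Dirichlet characters modulo $N$.
\begin{enumerate}
\item For all $N$ coprime to $S$ we have $\sum_\chi|\mathcal M(N,\chi)|^2\ll_{\Pi,f}N^n(\log 2N)^2$.
\item Let $\sigma$ be a supercuspidal representation of $\PGL_n(\Q_p)$. For every large prime $N$ there are $\gg_{\Pi,\sigma}N/(\log N)^2$ characters $\chi$ for which some cuspidal $\pi$ with central character $\chi$ satisfies $L(1/2,\Pi\times\pi)\ne0$, has conductor $N\cdot C(\sigma)$, and has $\pi_p$ an unramified twist of $\sigma$.
\end{enumerate}
\end{theorem}

\begin{remark}
These results have two limits. The terms of \eqref{moment} are not nonnegative in general, so we obtain no new bound for an individual $L$-value, and nothing beyond the Weyl exponent. Also, we show that the main term of \eqref{tau} is present for all $\tau$ outside a discrete set, but we do not decide when $A=B=0$.
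\end{remark}

The proofs are completed in Section \ref{section5}, and the plan is as follows. The Rankin--Selberg integral writes the moment as a unipotent period of a vector in $\Pi$, integrated over the center of $\GL_n$. The unipotent period belongs to the nilpotent orbit $(n,n)$, whose reductive stabilizer is $\GL_2$. In Section \ref{section4} we exchange roots until this $\GL_2$ is visible. The center of $\GL_n$ then becomes its diagonal torus. Section \ref{section3} shows that translation by $\bn(1/N)$ in this $\GL_2$ selects the forms of level $N$, with the weight $\varepsilon_N^n$. What remains is the equidistribution of Hecke translates of a geodesic.

Two points are new. The first is the use of the whole stabilizer $\GL_2$: its spectral gap takes the place of a factorization of the $L$-function. The second is the evaluation of the local weight, including a bound for oldforms which needs no Ramanujan conjecture. Root exchange is a standard tool \cite{JS,GRS}. Unipotent translates serve as test vectors in \cite{Ven,MV,BKL}, and our analysis on $\GL_2$ follows the spirit of \cite{Ven,MV}. That degree $2n$ should be dual to $\GL_2$ was suggested by an analogy with the duality of Argyres and Seiberg \cite{AS}.

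\section{Preliminaries}

\subsection{Notation and prerequisites}
Write $G_r=\GL_r$, and $U_r$ for its upper unipotent subgroup. Let $\psi$ be the standard character of $\A/\Q$, extended to $U_r$ by $\psi(u)=\psi(\sum u_{i,i+1})$. Put $[H]=H(\Q)\backslash H(\A)$; this has volume one when $H$ is unipotent. At a prime $q$, the groups $G_r(\Z_q)$ and $U_r(\Z_q)$ have volume one. We identify $\Q^\times\backslash\A^\times$ with $\R_{>0}\times\hat\Z^\times$, with measure $d^\times y\,du$. Right translation is denoted by $R$. Cusp forms are smooth, but need not be finite under the archimedean maximal compact subgroup. Implied constants may depend on $\Pi$ and $f$.

For $g\in G_r(\A)$ let
\[
\operatorname{ht}(g)=\sup_{0\ne v\in\Q^r}|\det g|^{1/r}\|vg\|^{-1}.
\]
A cusp form with unitary central character is $O_C(\operatorname{ht}^{-C})$ for every $C$. For a unitary cuspidal representation of $G_r$, the Satake parameters at $q$ and their inverses are at most $q^{1/2-1/(r^2+1)}$ in modulus \cite{LRS}.

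Let $G$ be a smooth function on $[\PGL_2]$, fixed by the principal congruence subgroup $K(M)$, with all derivatives in $L^2$. Write $\overline G$ for its mean value and
\[
G(\bn(t)\ba(y))=\sum_{r\in M^{-1}\Z}G_r(y)\psi(rt)\qquad(t\in\A,\ y>0).
\]
Let $\mathcal S(G)$ be an $L^2$-Sobolev norm of large fixed order at the real place. By Sobolev's inequality, $G\ll_M\mathcal S(G)$ on compact sets, and $G(\bn(t)\ba(y))\ll_M y^{1/2}\mathcal S(G)$ for $y\ge1$. Integration by parts in $t$ gives
\begin{equation}\label{sobolev}
G(\ba(y))-G_0(y)\ll_M y^{-1}\mathcal S(G-\overline G)\qquad(y\ge1).
\end{equation}

Suppose that $G$ is orthogonal to all characters of the determinant. For $(m,M)=1$, let $T_m$ be the unnormalized Hecke operator attached to the integral matrices of determinant $m$. For $q\mid M$, let $e_q$ be the average over the $q$-part of $K(M^2)$. The bound of Kim and Sarnak \cite{KS}, and the decay of matrix coefficients which follows from it \cite[Lemma 9.1]{Ven}, give
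\begin{equation}\label{gap}
\|T_mG\|\le d(m)m^{\frac12+\theta}\|G\|,\qquad
\|e_qR(\ba(r)_q)G\|\ll_{M,\epsilon}|r|_q^{\frac12-\theta-\epsilon}\|G\|
\end{equation}
for $0\ne r\in M^{-1}\Z$. These operators commute with derivatives, so \eqref{gap} holds for $\mathcal S$ too.

\subsection{Rankin--Selberg integrals}
For $\varphi\in\Pi$, let $W_\varphi$ be its $\psi$-Whittaker function. For a cusp form $\phi$ on $G_n$, let $W_\phi$ be its $\psi^{-1}$-Whittaker function. Let $Y\subset G_{2n}$ be the unipotent radical of the parabolic subgroup of type $(n+1,1,\dots,1)$. For $g\in G_n(\A)$ put $\xi_\varphi(g)=|\det g|^{\frac{1-n}2}W_\varphi(\diag(g,1_n))$ and
\begin{equation}\label{proj}
\begin{split}
\mathbb P\varphi(g)&=|\det g|^{\frac{1-n}2}\int_{[Y]}\varphi(y\diag(g,1_n))\psi^{-1}(y)\,dy\\
&=\sum_{\gamma\in U_n(\Q)\backslash G_n(\Q)}\xi_\varphi(\gamma g).
\end{split}
\end{equation}
This function decreases rapidly on $[G_n]$, also along the center. For large $\operatorname{Re}s$,
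\begin{equation}\label{unfold}
\int_{[G_n]}\mathbb P\varphi\cdot\phi\,|\det|^{s-\frac12}=\int_{U_n(\A)\backslash G_n(\A)}\xi_\varphi W_\phi\,|\det|^{s-\frac12}.
\end{equation}
The left side and $L^S(s,\Pi\times\pi)$ are entire. See \cite{Cog} for these facts.

\subsection{Small families and harmonic weights}
We take $f=\bigotimes_{v\in S}f_v$ with $f_v\in C_c^\infty(G_n(\Q_v))$. Cuspidality of $f_p$ means that $\int_{U(\Q_p)}f_p(xuy)\,du=0$ for all $x,y$ and every unipotent radical $U$ of a proper parabolic subgroup.

Let $K=G_n(\Z_q)$. Let $K_1(c)\subset K$ consist of the matrices whose last row is $(0,\dots,0,1)$ modulo $q^c$, and $K^1(c)$ of those whose first column is ${}^t(1,0,\dots,0)$ modulo $q^c$. For $c\le0$ both mean $K$. The involution $g\mapsto g^\iota=w_n{}^tg^{-1}w_n$ exchanges them, where $w_n$ is the antidiagonal permutation matrix. So, by \cite{JPSS81}, a generic representation of conductor $q^c$ has a unique line fixed by either group, and no vector fixed by $K_1(c')$ or $K^1(c')$ for $0\le c'<c$. Put $\mathbf K(N)=\prod_{q\notin S}K^1(v_q(N))$.

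\begin{definition}\label{weight}
For $\pi\in\mathcal F(N,\chi)$ set
\[
\omega_f(\pi)=\sum_\phi W_{\pi(f)\phi}(1)\overline{W_\phi(1)},
\]
where $\phi$ runs over an orthonormal basis of the $\mathbf K(N)$-fixed vectors of $\pi$ adapted to the maximal compact subgroup at $S$.
\end{definition}

The weight is nonnegative if $f=f_1*f_1^*$. Up to a constant and local factors at $N$, it is the Bessel distribution of $\pi_S$ at $f$ divided by $L^S(1,\pi,\mathrm{Ad})$.

Let $\sigma$ be a supercuspidal representation of $\PGL_n(\Q_p)$. Let $f_\sigma$ be a matrix coefficient of $\tilde\sigma$, restricted to $|\det|=1$. It is cuspidal and invariant under scalar units, and $\pi_p(f_\sigma)=0$ unless $\pi_p$ is an unramified twist of $\sigma$. As $\sigma$ is generic, we can and do choose it with
\begin{equation}\label{fsigma}
\int_{U_n(\Q_p)}f_\sigma(u)\psi^{-1}(u)\,du\ne0;
\end{equation}
see \cite[\S2, \S4]{LM}.

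\subsection{The local functional equation}
Let $\rho,\pi$ be generic representations of $G_n(\Q_q)$. Take $W_\rho\in\mathcal W(\rho,\psi)$, $W\in\mathcal W(\pi,\psi^{-1})$ and a Schwartz function $\Phi$ on $\Q_q^n$. With $e_n=(0,\dots,0,1)$, put
\[
Z(s,W_\rho,W,\Phi)=\int_{U_n\backslash G_n}W_\rho(g)W(g)\Phi(e_ng)|\det g|^s\,dg.
\]
Set $\widetilde W(g)=W(w_n{}^tg^{-1})$ and $\hat\Phi(v)=\int\Phi(v')\psi(v'\,{}^tv)\,dv'$. Then \cite{JPSS83,Cog}
\begin{equation}\label{FE}
\frac{Z(1-s,\widetilde W_\rho,\widetilde W,\hat\Phi)}{L(1-s,\tilde\rho\times\tilde\pi)}
=\omega_\pi(-1)^{n-1}\epsilon(s,\rho\times\pi,\psi)\frac{Z(s,W_\rho,W,\Phi)}{L(s,\rho\times\pi)}.
\end{equation}
If $\rho$ is unramified and $\pi$ has conductor $q^c$, then
\[
\epsilon(s,\rho\times\pi,\psi)=\omega_\rho(q)^c\,\epsilon(\tfrac12,\pi,\psi)^nq^{nc(\frac12-s)}.
\]
We also use $\epsilon(\frac12,\pi,\psi)\epsilon(\frac12,\tilde\pi,\psi)=\omega_\pi(-1)$.

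\section{Local integrals}\label{section3}

In this section $q\notin S$ is a prime, which we drop from the notation. Thus $\pi$ is the local component of a unitary cuspidal representation of $G_n$, and $\alpha=(\alpha_1,\dots,\alpha_{2n})$ is the Satake parameter of $\Pi$. We fix $x\in\Q_q$ of valuation $-c\le-1$, and assume that the conductor of $\pi$ divides $q^c$.

\subsection{Basics of Whittaker functions}
For a partition $\mu=(\mu_1,\dots,\mu_n)$, write $q^\mu=\diag(q^{\mu_i})$ and $s_\mu$ for the Schur polynomial. Let $\delta$ be the modulus character of the Borel subgroup of $G_n$. If $W$ is fixed by some $K_1(c')$ and $\mu_n=0$, put
\[
\lambda_W(\mu)=q^{-|\mu|/2}\delta^{-1/2}(q^\mu)W(q^\mu).
\]
Then $\sum_\mu|\lambda_W(\mu)|^2$ is the square of the Kirillov norm of $W$. This norm is $G_n$-invariant \cite{Ber}.

Write $L(\frac12+s,\pi)=\prod_j(1-X_jq^{-s})^{-1}$. The newvector $W^{\mathrm{new}}$ for $K_1$, normalized by $W^{\mathrm{new}}(1)=1$, satisfies
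\begin{equation}\label{new}
\lambda_{W^{\mathrm{new}}}(\mu)=s_\mu(X);
\end{equation}
see \cite{Mat,Miy}. The newvector for $K^1$ in $\mathcal W(\pi,\psi^{-1})$ is $W^\circ(g)=W^\vee(g^\iota)$, where $W^\vee\in\mathcal W(\tilde\pi,\psi)$ is the normalized newvector for $K_1$. We scale the invariant inner product so that $\|W^\circ\|=1$.

Let $W_\Pi$ be the normalized spherical Whittaker function of $\Pi$. For $W\in\mathcal W(\pi,\psi^{-1})$ consider
\[
\Psi(s,W)=\int_{U_n\backslash G_n}\psi(xg_{n1})\,W_\Pi(\diag(g,1_n))\,W(g)\,|\det g|^{s-\frac n2}\,dg .
\]

\begin{definition}
The local weight of $\pi$ is
\[
P(\pi)=\sum_W\frac{\Psi(s,W)}{L(s,\Pi\times\pi)}\Big|_{s=1/2}\overline{W(1)},
\]
where $W$ runs over an orthonormal basis of the $K^1(c)$-fixed vectors.
\end{definition}

By Shintani's formula and the Iwasawa decomposition,
\begin{equation}\label{iwasawa}
\Psi(s,W)=\sum_{\mu_1\ge\dots\ge\mu_n\ge0}s_\mu(\alpha)\,q^{-s|\mu|}\,\delta^{-1/2}(q^\mu)\,(A_{\mu_n}W)(q^\mu),
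\end{equation}
where
\[
A_j=\int_K\psi(xq^jk_{n1})\pi(k)\,dk.
\]
The kernel of $A_j$ is left invariant under $K_1(c-j)$. Hence $A_jW$ is fixed by $K_1(c-j)$.

\subsection{Main local result}

\begin{proposition}\label{newweight}
If $\pi$ has conductor $q^c$, then
\[
P(\pi)=\frac{q^{-nc/2}}{1-q^{-n}}\,\omega_\pi(x)^{-1}\,\epsilon(\tfrac12,\tilde\pi,\psi)^n.
\]
\end{proposition}

\begin{proof}
The basis consists of $W^\circ$. We have $A_j=0$ for $j\ge1$, and $A_0W^\circ=\kappa W^{\mathrm{new}}$ for a scalar $\kappa$. By \eqref{new}, \eqref{iwasawa} and Cauchy's identity, $\Psi(s,W^\circ)=\kappa L(s,\Pi\times\pi)$. So $P(\pi)=\kappa$.

The scalar $\kappa$ does not involve $\Pi$, and we compute it from another integral. Let $\rho$ be unramified and tempered on $G_n$, with normalized spherical vector $W_\rho$. Let $\Phi(v)=\psi(xv_1)\mathbf 1_{\Z_q^n}(v)$. Then $Z(s,W_\rho,W^\circ,\Phi)$ is the series \eqref{iwasawa}, with $\alpha$ replaced by the parameter of $\rho$. It therefore equals $\kappa L(s,\rho\times\pi)$.

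On the dual side, $\widetilde W^\circ(g)=W^\vee(gw_n)$, and $\hat\Phi$ is the indicator function of $(-x,0,\dots,0)+\Z_q^n$. Substitute $g\mapsto-xgw_n$. The condition imposed by $\hat\Phi$ becomes $e_ng\equiv e_n\bmod q^c$. In Iwasawa coordinates $g=q^\mu k$, this says $\mu_n=0$ and $k\in K_1(c)$. Applying \eqref{new} to $W^\vee$, we find that the left side of \eqref{FE} is
\[
\omega_\rho(q)^c\,\omega_\pi(-x)^{-1}\,q^{nc(1-s)}\operatorname{vol}K_1(c),\qquad\operatorname{vol}K_1(c)=\frac{q^{-nc}}{1-q^{-n}}.
\]
The right side is $\omega_\pi(-1)^{n-1}\omega_\rho(q)^c\epsilon(\frac12,\pi,\psi)^nq^{nc(1/2-s)}\kappa$. Solving for $\kappa$ gives the formula.
\end{proof}

\subsection{The bound for oldforms}

\begin{proposition}\label{oldweight}
If $c=1$ and $\pi$ is unramified, then $P(\pi)\ll_nq^{-n/2+n\vartheta}$.
\end{proposition}

\begin{proof}
Put $\Omega=\sum_W\overline{W(1)}W$, the sum being over the basis above. Then $P(\pi)$ is the value of $\Psi(s,\Omega)/L(s,\Pi\times\pi)$ at $s=1/2$.

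\textbf{Step 1. The size of $A_0\Omega$.}
Since $|X_j|\le q^{-1/(n^2+1)}$, the Kirillov norm of the spherical vector is $\asymp_n1$. So the Kirillov norm is comparable with $\|\cdot\|$, and the same holds for $\tilde\pi$. If $W$ is fixed by $K^1(1)$, then $W(g^\iota)$ is a $K_1(1)$-fixed vector of $\tilde\pi$ of the same norm. Its value at $1$ is at most its Kirillov norm. Hence $W(1)\ll\|W\|$, which means that $\|\Omega\|\ll1$.

The kernel of $A_0^*A_0$ at $k$ is the average of $\psi(xv(k-1)\,{}^t(1,0,\dots,0))$ over the nonzero row vectors $v$ modulo $q$. It equals $(q^n\mathbf 1_{K^1(1)}(k)-1)/(q^n-1)$. As $K^1(1)$ has index $q^n-1$, we get $\|A_0\|\le q^{n/2}/(q^n-1)$. Thus $W^*=A_0\Omega$ satisfies
\begin{equation}\label{small}
\lambda_{W^*}(\mu)\ll q^{-n/2}\qquad\text{for all }\mu.
\end{equation}

\textbf{Step 2. The space of oldvectors.}
Let $\mathbf y=(y_1,\dots,y_{n-1})$ be variables, and let $\mathcal Q$ be the span of their elementary symmetric polynomials of degrees $0,\dots,n-1$. For $Q\in\mathcal Q$ define $\lambda_Q$ by
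\[
Q(\mathbf y)\prod_{j,i}(1-X_jy_i)^{-1}=\sum_{\mu_n=0}\lambda_Q(\mu)s_\mu(\mathbf y).
\]
By the theory of oldforms \cite[Theorem 1]{Ree}, every $K_1(1)$-fixed $W$ has $\lambda_W=\lambda_Q$ for some $Q\in\mathcal Q$. Let $Q^*$ correspond to $W^*$. Multiplying out the denominator and using \eqref{small}, we see that its coefficients are $O(q^{-n/2})$.

Put $\alpha'=q^{1/2-s}\alpha$ and $E(t)=\prod_a(1-\alpha'_at)$, so that $L(s,\Pi\times\pi)=\prod_jE(X_j)^{-1}$. For large $\operatorname{Re}s$ set
\[
\ell(Q)=L(s,\Pi\times\pi)^{-1}\sum_{\mu_n=0}\lambda_Q(\mu)s_\mu(\alpha').
\]
For $j\ge1$ the vector $A_j\Omega$ is the normalized spherical vector. So \eqref{iwasawa} gives
\begin{equation}\label{three}
\frac{\Psi(s,\Omega)}{L(s,\Pi\times\pi)}=1-\ell(1)+\ell(Q^*).
\end{equation}

\textbf{Step 3. Interpolation.}
The polynomial $H(t)=\ell\big(\prod_i(1-ty_i)\big)$ has degree less than $n$. Up to sign, its coefficients are the values of $\ell$ on the basis of $\mathcal Q$. At $t=X_j$ the function $\lambda_Q(\mu)$ is the Schur polynomial in the $X_i$ with $i\ne j$. Cauchy's identity then gives $H(X_j)=E(X_j)$. Consequently
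\[
E(t)=E_1(t)\prod_j(t-X_j)+H(t)
\]
for a polynomial $E_1$. This is clear for distinct $X_j$, and follows in general by continuity. We may now put $s=1/2$. Since $|\prod\alpha_a|=1$, the coefficients of $E$ are $O(q^{n\vartheta})$. Since $|X_j|\le1$, so are those of $E_1$ and $H$. Hence $\ell(Q^*)\ll q^{n\vartheta-n/2}$. Finally
\[
|1-\ell(1)|=|E_1(0)|\prod_j|X_j|\ll q^{n\vartheta-n/2},
\]
and \eqref{three} gives the bound.
\end{proof}

\section{The reciprocity formula}\label{section4}

We embed $\GL_2$ in $G_{2n}$ by $\jmath\mat abcd=\mat{a1_n}{b1_n}{c1_n}{d1_n}$. In this section $N$ is coprime to $S$, and $\chi$ is a unitary Hecke character of conductor dividing $N$.

\subsection{Setting up the left side}
Put $\xi_S(g)=\int_{U_n(\Q_S)}f(ug)\psi^{-1}(u)\,du$. At each place, the Kirillov model of $\Pi$ contains $C_c^\infty(U_{2n-1}\backslash G_{2n-1},\psi)$; see \cite{Cog}, and \cite{Jac,Kem} for the archimedean case. Moreover $U_n\backslash G_n$ is closed in $U_{2n-1}\backslash G_{2n-1}$. So there is $\varphi\in\Pi$, normalized and spherical outside $S$, such that the $S$-part of $\xi=\xi_\varphi$ is $\xi_S$. We fix it once and for all.

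For $t\in\A$ let $\varphi_t=R(\jmath(\bn(t)))\varphi$. Since $\diag(g,1_n)\jmath(\bn(t))=\mat{1_n}{tg}0{1_n}\diag(g,1_n)$, we have
\begin{equation}\label{multiplier}
\xi_{\varphi_t}(g)=\psi(tg_{n1})\xi(g).
\end{equation}
For $z\in\A^\times$ put
\[
\mathcal P(z,t)=\int_{[U_n]}\mathbb P\varphi_t(zu)\psi^{-1}(u)\,du.
\]

\begin{proposition}\label{left}
We have, with absolute convergence,
\[
\int_{\Q^\times\backslash\A^\times}\mathcal P(z,t_N)\chi(z)\,d^\times z
=\sum_{N'\mid N}\ \sum_{\pi\in\mathcal F(N',\chi)}\omega_f(\pi)L^S(\tfrac12,\Pi\times\pi)\prod_{q\mid N}P(\pi_q),
\]
where the local weights are formed with $x=1/N$.
\end{proposition}

\begin{proof}
Let $\Theta(g)=\int_{\Q^\times\backslash\A^\times}\mathbb P\varphi_{t_N}(zg)\chi(z)\,d^\times z$. This function has central character $\chi^{-1}$, and it and its derivatives are bounded. By \eqref{multiplier} it is fixed by $\mathbf K(N)$.

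It is also cuspidal. Indeed, write $f_p=e*f_p$ with $e$ the idempotent of a small open subgroup. Then $\Theta=R(\check f_p)\Theta'$, where $\check f_p(g)=f_p(g^{-1})$ and $\Theta'$ is built with $e$ in place of $f_p$. Convolution with a cuspidal function kills all constant terms.

So $\Theta$ has an absolutely and locally uniformly convergent expansion in the $\overline\phi$, where $\phi$ runs over orthonormal bases of the $\mathbf K(N)$-fixed vectors in the cuspidal $\pi$ with central character $\chi$. Taking the Whittaker coefficient, we find that the left side is
\[
\sum_\pi\sum_\phi\overline{W_\phi(1)}\int_{[G_n]}\mathbb P\varphi_{t_N}\cdot\phi .
\]
Apply \eqref{unfold} and continue to $s=1/2$. The places in $S$ give $\int f(g)W_{\phi,S}(g)\,dg$. The primes outside $S$ which do not divide $N$ give their $L$-factors. By \eqref{multiplier}, the primes dividing $N$ give the integrals $\Psi$. The sum over $\phi$ factors as stated.
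\end{proof}

\subsection{Computing the right side}
Say that an $n\times n$ matrix has degree $\ge d$ if its $(i,j)$ entries vanish for $j-i<d$. For $0\le r\le n-1$, let $V_r$ be the set of matrices $\mat ABCD$ such that
\begin{itemize}
\item $A$ and $D$ lie in $U_n$;
\item $B$ has degree $\ge1-r$ and its first column is zero;
\item $C$ has degree $\ge1+r$.
\end{itemize}
A product of a block $B$ and a block $C$ has degree $\ge2$. It follows that $V_r$ is a unipotent group, and that $\psi_V=\psi(\sum_i(A+D)_{i,i+1})$ is a character of it. For $\varphi_1\in\Pi$ define
\[
\mathcal C_r(\varphi_1;g)=\int_{[V_r]}\varphi_1(vg)\psi_V^{-1}(v)\,dv.
\]
At one end, $V_{n-1}=YU_n$. So \eqref{proj} gives
\begin{equation}\label{end}
\mathcal P(z,t)=|z|^{-n(n-1)/2}\,\mathcal C_{n-1}\big(\varphi;\jmath(\ba(z)\bn(t))\big).
\end{equation}
At the other end, $V_0$ is the unipotent radical of a parabolic subgroup of type $(2,\dots,2)$, and all of $\jmath(\GL_2)$ normalizes $V_0$ and fixes $\psi_V$. Thus
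\[
F_{\varphi_1}(h)=\mathcal C_0(\varphi_1;\jmath(h))
\]
is a smooth function on $[\PGL_2]$. The group $V_0$ fixes the row vectors supported on the coordinates $n$ and $2n$, and $\jmath(h)$ acts on them by $h$. Hence $\operatorname{ht}(v\jmath(h))\ge\operatorname{ht}(h)$. So $F_{\varphi_1}$ and its derivatives decrease rapidly.

\begin{proposition}\label{right}
There is $\varphi'\in\Pi$, spherical outside $S$, such that
\[
\mathcal P(z,t)=F_{\varphi'}(\ba(z)\bn(t))\qquad\text{for all }z\in\A^\times,\ t\in\A.
\]
\end{proposition}

\begin{proof}
Put $b=\jmath(\ba(z)\bn(t))$. Conjugation by $\jmath(\bn(t))$ sends $\mat ABCD$ to
\[
\begin{pmatrix}A+tC&B+t(D-A)-t^2C\\C&D-tC\end{pmatrix}.
\]
So $b$ normalizes every $V_r$ and fixes $\psi_V$.

Fix $1\le r\le n-1$. Let $\mathcal X$ be the group of $\mathbf x=\mat1B01$ whose only entries in $B$ are $\beta_i=B_{i,i+1-r}$, $r<i\le n$. Let $\mathcal Y$ be the group of $\mathbf y=\mat10C1$ whose only entries in $C$ are $\gamma_k=C_{k,k+r}$, $1\le k\le n-r$. The group $V^\circ=V_r\cap V_{r-1}$ is normal in both $V_r=V^\circ\mathcal X$ and $V_{r-1}=V^\circ\mathcal Y$. We have
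\[
\mathbf x\mathbf y\mathbf x^{-1}=\begin{pmatrix}1+BC&-BCB\\C&1-CB\end{pmatrix}\in V^\circ\mathbf y.
\]
The value of $\psi_V$ on this element is $\psi\langle\mathbf x,\mathbf y\rangle$, where
\[
\langle\mathbf x,\mathbf y\rangle=\sum_{k=1}^{n-r}\gamma_k(\beta_{k+r-1}-\beta_{k+r}),\qquad\beta_r=0.
\]
This pairing is perfect over $\Z$.

Let $\varphi_1\in\Pi$, and let $\mathcal C^\circ$ be its $\psi_V$-coefficient along $[V^\circ]$. The Fourier coefficients of $\mathbf y\mapsto\mathcal C^\circ(\mathbf yg)$ on $[\mathcal Y]$ are the numbers $\mathcal C_{r-1}(\varphi_1;\mathbf xg)$ with $\mathbf x\in\mathcal X(\Q)$. Their sum is $\mathcal C^\circ(g)$, and it converges absolutely and locally uniformly in $g$. Integrating over $[\mathcal X]$ and then moving $\mathbf x$ past $b$, we get
\begin{equation}\label{exchange}
\mathcal C_r(\varphi_1;b)=|z|^{n-r}\int_{\mathcal X(\A)}\mathcal C_{r-1}(\varphi_1;b\mathbf x)\,d\mathbf x.
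\end{equation}

Suppose that $\varphi_1=\int_{\mathcal Y(\A)}\eta(\mathbf y)R(\mathbf y)\varphi_2\,d\mathbf y$ with $\eta\in C_c^\infty(\mathcal Y(\A))$, and put $\hat\eta(\mathbf x)=\int\eta(\mathbf y)\psi\langle\mathbf x,\mathbf y\rangle\,d\mathbf y$. Since $b$ normalizes $V_{r-1}$ and fixes $\psi_V$,
\[
\mathcal C_{r-1}(\varphi_1;b\mathbf x)=\hat\eta(\mathbf x)\,\mathcal C_{r-1}(\varphi_2;b\mathbf x).
\]
Therefore \eqref{exchange} reads
\begin{equation}\label{step}
\mathcal C_r(\varphi_1;b)=|z|^{n-r}\,\mathcal C_{r-1}(\varphi_3;b),\qquad
\varphi_3=\int_{\mathcal X(\A)}\hat\eta(\mathbf x)R(\mathbf x)\varphi_2\,d\mathbf x.
\end{equation}
As $\hat\eta$ is a Schwartz function, $\varphi_3$ is a smooth vector of $\Pi$. It does not depend on $b$.

Now let $\varphi_1$ be any vector which is spherical outside $S$. By the Dixmier--Malliavin theorem, it is a finite sum of such convolutions in which $\varphi_2$ is spherical and $\eta_q=\mathbf 1_{\mathcal Y(\Z_q)}$ at all $q\notin S$. At these primes $\hat\eta_q=\mathbf 1_{\mathcal X(\Z_q)}$. So the first identity in \eqref{step} holds with some $\varphi_3$ spherical outside $S$. Apply this for $r=n-1,\dots,1$. The factors $|z|^{n-r}$ multiply to $|z|^{n(n-1)/2}$, and \eqref{end} finishes the proof.
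\end{proof}

Define
\[
F(h)=\int_{\hat\Z^\times}F_{\varphi'}(h\ba(u))\,du,\qquad
I(N,\chi)=\int_{\Q^\times\backslash\A^\times}F(\ba(z)\bn(t_N))\chi(z)\,d^\times z.
\]
The average over $u$ acts only at the primes of $S$, where $t_N=0$ and $\chi$ is unramified. So it does not change the torus integral. Propositions \ref{left} and \ref{right} give
\begin{equation}\label{recip}
I(N,\chi)=\sum_{N'\mid N}\ \sum_{\pi\in\mathcal F(N',\chi)}\omega_f(\pi)L^S(\tfrac12,\Pi\times\pi)\prod_{q\mid N}P(\pi_q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm2}]
The conductor of a representation is divisible by that of its central character. So only $N'=N$ occurs in \eqref{recip}, and we insert Proposition \ref{newweight}.
\end{proof}

We also need to know that $F$ can be nonzero.

\begin{lemma}\label{nonzero}
Let $f_p=f_\sigma$, and let $f_q=\mathbf 1_{G_n(\Z_q)}$ at the other primes of $S$. Let $f_\infty\ge0$ be positive at $1$ and supported close enough to $1$. Then $F(1)=F_0(1)\ne0$.
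\end{lemma}

\begin{proof}
Suppose that $\xi(\gamma u)\ne0$ with $\gamma\in G_n(\Q)$ and $u\in U_n(\A)$. Consider the $j\times j$ minors formed from the last $j$ rows of $\gamma u$. They are invariant under $U_n(\A)$ on the left. So at the finite places they lie in $L^{-1}\hat\Z$, for an integer $L$ independent of $f_\infty$. At the real place they are within $1/(2L)$ of the minors of the identity matrix, if the support of $f_\infty$ is small.

The lexicographically first nonzero minor of $\gamma$ is not changed by $u$. It is thus a nonzero element of $L^{-1}\Z$ within $1/(2L)$ of $0$ or $1$. Hence it equals $1$ and is formed from the last $j$ columns. This holds for all $j$, so $\gamma\in U_n(\Q)$.

By \eqref{proj} and \eqref{multiplier}, we get $\mathcal P(1,t)=\xi(1)$ for all $t$. The same is true of $\mathcal P(z,t)$ for $z\in\hat\Z^\times$, since $\xi$ is invariant under these scalars. So $F(\bn(t))=\xi(1)$, which is nonzero by \eqref{fsigma}.
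\end{proof}

\section{Completing the proofs}\label{section5}

Choose $M$, divisible by exactly the primes in $S$, such that $K(M)$ fixes $F$. Put $F^*=R(w_2)F$, with $w_2$ embedded diagonally. Both $F$ and $F^*$ are right invariant under $\ba(\hat\Z^\times)$. They are therefore orthogonal to the nontrivial characters of the determinant, and \eqref{gap} applies to $F-\overline F$ and $F^*-\overline F$.

\subsection{Prime level}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $w=i\tau$ and $\chi=|\cdot|^w$. Put $G=T_NF$. The cosets defining $T_N$ are represented at the place $N$ by $\ba(N)\bn(b/N)$, $b\bmod N$, and by $\ba(1/N)$. Changing variables in $z$, we obtain
\begin{equation}\label{hecke}
\int_0^\infty G(\ba(y))y^w\,d^\times y=N^w(N-1)I(N,\chi)+(N^w+N^{-w})I(1,\chi).
\end{equation}
The same representatives give
\begin{equation}\label{constant}
G_0(y)=NF_0(y/N)+F_0(Ny).
\end{equation}
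By \eqref{gap} we have $\mathcal S(G-\overline G)\ll N^{1/2+\theta}$, where $\overline G=(N+1)\overline F$. Use \eqref{constant} for $1\le y\le2$ and all primes $N\notin S$. With Bertrand's postulate, this shows that
\[
F_0(y)=\overline F+O(y^{1/2-\theta})\qquad(y\to0).
\]
So $D(w)=\int_0^\infty F_0(y)y^w\,d^\times y$ continues from $\operatorname{Re}w>0$ to $\operatorname{Re}w>\theta-1/2$. Its only possible pole is a simple one at $0$, with residue $\overline F$. Define $D^*$ in the same way from $F^*$.

Let $\tau\ne0$. By \eqref{sobolev} and \eqref{constant},
\begin{align*}
\int_1^\infty G(\ba(y))y^w\,d^\times y&=N^{1+w}\int_{1/N}^\infty F_0(y)y^w\,d^\times y+O(N^{\frac12+\theta})\\
&=N^{1+w}D(w)-\frac{N\overline F}w+O(N^{\frac12+\theta}).
\end{align*}
We have $G(\ba(1/y))=(T_NF^*)(\ba(y))$. So the range $y\le1$ gives the same expression with $D^*$ and $-w$, and the two terms containing $\overline F$ cancel. Now \eqref{hecke} yields
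\begin{equation}\label{Iasymp}
N^wI(N,\chi)=N^wD(w)+N^{-w}D^*(-w)+O(N^{\theta-\frac12}).
\end{equation}
The error is uniform for bounded $\tau$. As $\tau\to0$, the main term tends to $2\overline F\log N+B$, where $B$ is the sum of the constant Laurent coefficients of $D$ and $D^*$ at $0$. So \eqref{Iasymp} holds at $\tau=0$ with this main term, and we set $A=2\overline F$.

It remains to use \eqref{recip}. The sum over $\mathcal F(1,\chi)$ of $|\omega_f(\pi)L^S(\frac12,\Pi\times\pi)|$ converges, by Proposition \ref{left} at level $1$. By Proposition \ref{oldweight}, the oldforms therefore contribute $O(N^{n\vartheta-n/2})$. By Proposition \ref{newweight}, the newforms contribute
\[
N^{-w-n/2}(1-N^{-n})^{-1}\mathcal M(N,\chi).
\]
Both asymptotic formulas follow. For $f$ as in Lemma \ref{nonzero} we have $F_0\ne0$, so $D$ is not identically zero.
\end{proof}

\begin{remark}
The constant term $F_0$ collects the $\gamma$ in \eqref{proj} with $\gamma_{n1}=0$. For $n=2$ only scalar $\gamma$ survive the integration over $[U_2]$, and we find
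\[
D(w)=\frac{L^S(1+w,\Pi,\wedge^2)}{\zeta^S(2+2w)}\int_{\Q_S^\times}\xi_S(z)|z|^w\,d^\times z.
\]
\end{remark}

\subsection{Varying the nebentypus}
For $b\in(\Z/N\Z)^\times$ put
\[
J(b)=\int_0^\infty F(\ba(y)\bn(bt_N))\,d^\times y.
\]
Regard a character $\chi$ modulo $N$ as a character of $\hat\Z^\times$. Then $I(N,\chi)$ is the average of $\chi(b)J(b)$ over $b$. The vectors $(0,1)$ and $(1,0)$ show that the argument of $F$ has height at least $\max(y^{1/2},y^{-1/2}/N)$. Hence $J(b)\ll\log2N$, and Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{\chi\bmod N}|I(N,\chi)|^2\ll(\log2N)^2.
\end{equation}

\begin{lemma}\label{first}
Keep the finite components of $f$ from Lemma \ref{nonzero}. One can choose $f_\infty$, $m\in\Q^\times$ and $c\ne0$ such that, for all large primes $N$,
\[
\frac1N\sum_{b\in(\Z/N\Z)^\times}J(b)\psi_N(-mb/N)=c+O(N^{-1/10}).
\]
\end{lemma}

\begin{proof}
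Start from the function $f$ of Lemma \ref{nonzero}. Some $F_m$ with $m\ne0$ is not identically zero. Otherwise $F(\bn(t)\ba(y))=F(\ba(y))$ would tend to $0$ as $y\to0$, uniformly in $t$. Long closed horocycles equidistribute \cite{Sar}, so this would force $F(1)=0$.

Choose $\eta\in C_c^\infty(\R^\times)$ with $c=\int\eta(my)F_m(y)\,d^\times y\ne0$. Replace $f_\infty(g)$ by $\eta(g_{n1})f_\infty(g)$. By \eqref{multiplier} and Proposition \ref{right}, we may take as the new $F$ the convolution of the old one along $\bn(\R)$ with the Fourier transform of $\eta$. This multiplies $F_r(y)$ by $\eta(ry)$. From now on, therefore, $\overline F=0$, $F_r(y)=0$ unless $|r|y\asymp1$, and $\int F_m(y)\,d^\times y=c$.

We claim that
\begin{equation}\label{coefficient}
F_r(y)\ll|r|^{-1/3}.
\end{equation}
Let $r'$ be the part of $|r|$ coprime to $M$, and set
\[
G=r'^{-1}T_{r'}\prod_{q\mid M}e_qR(\ba(r)_q)F.
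\]
Then $F_r(y)$ is the value of the Whittaker function of $G$ at the real point $\ba(ry)$. At $q\nmid M$, this is the usual action of Hecke operators on Fourier coefficients. At $q\mid M$, it follows from the Iwahori factorization of $K(M^2)$, whose lower triangular part fixes $R(\ba(r)_q)F$. So $F_r(y)\ll\mathcal S(G)\ll|r|^{\theta-1/2+\epsilon}$ by \eqref{gap}, which proves the claim.

Split the integral $J(b)$ at $y_0=N^{-6/5}$.

\textbf{Case 1. $y\ge y_0$.}
Adding the term $b=0$ costs $O(1/N)$. The sum over $b$ then selects the $F_r$ with $r\equiv m\bmod N$. The term $r=m$ gives $c$. The others vanish unless $N\ll|r|\ll N^{6/5}$. There are $O(N^{1/5})$ of them, and by \eqref{coefficient} they contribute $O(N^{1/5-1/3})$.

\textbf{Case 2. $y\le y_0$.}
Put $y^*=1/(N^2y)$. Multiply the argument of $F$ on the left by the rational matrix $\ba(N^{-2})w_2$. At $N$, use
\[
w_2\bn(x)=\begin{pmatrix}-1/x&1\\0&x\end{pmatrix}\begin{pmatrix}1&0\\1/x&1\end{pmatrix},\qquad x=b/N.
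\]
This gives
\[
F(\ba(y)\bn(bt_N))=\sum_rF_r^*(y^*)\,\psi_N\big(r/(bN)\big).
\]
The sum over $b$ is now a Kloosterman sum, which is at most $2\sqrt N$ by Weil's bound. Parseval's identity for $F^*$ and for its first derivative, together with the Cauchy--Schwarz inequality, gives $\sum_r|F_r^*(y^*)|\ll(y^*)^{-1/2}$. So this range contributes $O(\sqrt{Ny_0})=O(N^{-1/10})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Part (1) follows from Theorem \ref{Thm2} and \eqref{parseval}.

For part (2), take $f$ as in Lemma \ref{first} and expand $J$ in characters. Gauss sums have modulus at most $\sqrt N$, so $\sum_\chi|I(N,\chi)|\gg\sqrt N$. By \eqref{parseval} and the Cauchy--Schwarz inequality, $I(N,\chi)\ne0$ for $\gg N/(\log N)^2$ characters, and at most one of them is imprimitive. For each of the others, Theorem \ref{Thm2} provides $\pi\in\mathcal F(N,\chi)$ with $\omega_f(\pi)L^S(\frac12,\Pi\times\pi)\ne0$. By the choice of $f$, the component $\pi_p$ is an unramified twist of $\sigma$, and $\pi$ is unramified at the other primes of $S$. Local $L$-factors have no zeros, so $L(\frac12,\Pi\times\pi)\ne0$.
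\end{proof}

\end{document}
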